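\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sel}{\mathsf{select}}
\newcommand{\Eval}{\mathsf{Eval}}
\newcommand{\Interp}{\mathsf{Interp}}
\newcommand{\bx}{\mathbf{x}}
\DeclareMathOperator{\rev}{rev}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\lcm}{lcm}

\title{Polynomial GCD in Nearly Linear Size and Doubly Logarithmic Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $\eps>0$, we construct arithmetic circuits of size $O(n^{1+\eps})$ and depth $O(\log\log n)$ that compute (piecewise) the greatest common divisor of two polynomials of degree at most $n$, over any field of characteristic zero or greater than $2n$. In constant depth we obtain size $O(n^{1.69})$. The same bounds hold for the resultant, the B\'ezout coefficients, and the squarefree part. Andrews and Wigderson computed the GCD in constant depth and polynomial size. Nearly linear size at polylogarithmic depth was previously known only in the sense of border complexity.

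The main ingredient is an algebraic algorithm for multivariate multipoint evaluation that moves a grid onto the given points along a path of low degree. It also shows that modular composition takes $n^{1+o(1)}$ arithmetic operations over every field.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

An algebraic algorithm can be efficient by using few operations, or by arranging its operations in few parallel rounds. For arithmetic circuits these two measures are size and depth. Polynomial multiplication and division with remainder have circuits that do well on both at once, with nearly linear size and polylogarithmic depth. For the greatest common divisor (GCD), the two goals have been reached by different algorithms.

The half-GCD algorithm computes the GCD of two polynomials of degree $n$ with $\widetilde O(n)$ operations \cite[Chapter 11]{vzGG13}, but each of its recursive calls waits for the previous one. Borodin, von zur Gathen, and Hopcroft \cite{BGH82} used linear algebra to obtain $O(\log^2 n)$ parallel time with polynomially many operations. Andrews and Wigderson \cite{AW24} then proved that constant depth suffices if gates have unbounded fan-in and the characteristic is zero or greater than $2n$. Bhattacharjee, Kumar, Rai, Ramanathan, Saptharishi, and Saraf \cite{BKR25} extended this to all sufficiently large fields. These circuits bypass Euclid's algorithm, whose full remainder sequence has no constant-depth circuits of polynomial size in characteristic zero \cite{Fer26}. Implemented directly, all of these parallel algorithms use at least quadratically many operations.

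Andrews, Kumar, and Rai \cite{AKR25} recently took up the problem of combining nearly linear size with polylogarithmic depth, and solved it for \emph{border} complexity. Over any infinite field, and given the degree of the GCD in advance, their circuits have size $\widetilde O(n)$ and polylogarithmic depth. These circuits use a formal parameter, may divide by it, and output the GCD up to terms that vanish with the parameter. Exact computation was left open, as was computing the degree of the GCD.

The same paper gives a border result for \emph{modular composition}, the problem of computing $u(g)\bmod h$ from polynomials $u,g,h$ of degree at most $n$. Brent and Kung \cite{BK78} solved it with $\widetilde O(n^{(\omega+1)/2})$ operations, where $\omega$ is the exponent of matrix multiplication. Neiger, Salvy, Schost, and Villard lowered this to $O(n^{1.43})$ with a randomized algorithm \cite{NSSV24}, and then to $\widetilde O(n^{(\omega+3)/4})$ for generic inputs \cite{NSSV26}. The latter exponent is at least $5/4$, whatever the value of $\omega$. Nearly linear bounds are known over finite fields, where Kedlaya and Umans \cite{KU11} work with the bits of the input, and for the modulus $h=x^n$ \cite{KL24}. An algebraic algorithm of nearly linear complexity for the general case has long been sought (see \cite[Problem 2.4]{BCS97} and \cite[Problem 12.19]{vzGG13}).

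\subsection{Our Results}

We use the circuit model of \cite{AW24}. Gates have unbounded fan-in, size is the number of wires, and a \emph{piecewise} circuit may test field elements for zero. All of our circuits are exact and are correct on every input. The constants hidden in the statements below depend only on $\eps$.

Our main theorem brings the size of a parallel GCD computation down to nearly linear.

\begin{theorem}[see Theorem~\ref{thm:gcd} and Corollary~\ref{cor:bezout}]\label{thm:main}
Let $\F$ have characteristic zero or greater than $2n$, and let $\eps>0$. The GCD, LCM, and B\'ezout coefficients of two polynomials of degree at most $n$ can be computed piecewise in size $O(n^{1+\eps})$ and depth $O(\log\log n)$.
\end{theorem}

With gates of fan-in two we get size $n^{1+o(1)}$ and depth $O(\log n\,(\log\log n)^2)$, and the circuit finds the degree of the GCD by itself (Corollary~\ref{cor:fanin}). This answers both questions of \cite{AKR25} in characteristic zero and in large characteristic.

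If the depth must be constant, as in the main theorem of \cite{AW24}, we can still make the size subquadratic.

\begin{theorem}[see Theorem~\ref{thm:gcd} and Corollary~\ref{cor:bezout}]\label{thm:mainconst}
Under the same hypotheses, these problems can be solved piecewise in constant depth and size $O(n^{(\omega+1)/2+\eps})$. With $\omega<2.372$ \cite{ADV25}, this is $O(n^{1.69})$.
\end{theorem}

Both pairs of bounds also hold for the resultant (Theorem~\ref{thm:charpoly}) and the squarefree part (Lemma~\ref{lem:squarefree}). They extend to the GCD of $m\le n^{O(1)}$ polynomials, with size multiplied by $m$ (Theorem~\ref{thm:many}). Theorem~\ref{thm:main} rests on the following result, which needs no assumption on the field.

\begin{theorem}[see Theorem~\ref{thm:modcomp} and Corollary~\ref{cor:allfields}]\label{thm:mainmc}
Over every field, composition modulo a monic polynomial can be computed by division-free circuits of size $n^{1+o(1)}$ and polylogarithmic depth.
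\end{theorem}

Our results have three limitations. We do not obtain constant depth and nearly linear size in the same circuit. Our GCD circuits need the same hypothesis on the characteristic as \cite{AW24}, whereas \cite{BKR25,AKR25} allow small characteristic. Finally, our factor $n^{o(1)}$ is larger than the polylogarithmic factor in the border results of \cite{AKR25}.

\subsection{Our Techniques and Their Origins}

The proof is a chain of reductions, from the GCD to modular composition and from there to evaluating a multivariate polynomial at many points. The second reduction is due to Kedlaya and Umans \cite{KU11}. It produces a polynomial $f$ in $m$ variables with degree less than $d$ in each, to be evaluated at roughly $d^m\approx n$ arbitrary points. We take $d\approx\log n$, so the \emph{total} degree of $f$ is only $O(\log^2 n)$.

Evaluation is easy when the points form a grid. We match each given point $a_q$ with a grid point $q$, and consider the moving point $q+t(a_q-q)$. The value of $f$ at this point is a polynomial in $t$ of degree less than $k=md$. It is therefore enough to compute over the ring $\F[t]/(t^k)$ and to set $t=1$ at the end. Over this ring the moving points reduce to a grid modulo $t$, so the interpolation problems we meet are always solvable. Newton iteration lifts their solutions from the grid in $\log k=O(\log\log n)$ rounds.

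Deforming an easy instance is an old idea. It appears in Strassen's elimination of divisions \cite{Str73}, in symbolic homotopy methods \cite{HKP00}, and in the work of Bl\"aser and Jindal \cite{BJ19} on which \cite{AKR25} builds. In \cite{AKR25} it is the roots of the modulus that are deformed. The output then has high degree in the parameter, and only its leading behavior is affordable. We deform \emph{after} the Kedlaya--Umans reduction, when the degree is small enough to keep every term.

To evaluate at the moving points, we split them into slices. On each slice we replace the monomials in one block of variables by interpolating polynomials in the other blocks, and recurse. Replacements of this kind are used by N\"usken and Ziegler \cite{NZ04} and in \cite{NSSV26}. Van der Hoeven and Lecerf \cite{HL21,HL23} showed that, for a fixed number of variables, nearly linear evaluation is possible once suitable data about the points have been precomputed. The obstacle has been the cost of that precomputation \cite{HL25}. Our contribution is that near a grid such data can be built in nearly linear size, using the evaluation algorithm itself.

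For the first reduction we follow Andrews and Wigderson in working with the power sums of the roots, an approach they trace to Bostan, Flajolet, Salvy, and Schost \cite{BFSS06}. The power sums we need come from transposing modular composition, as in Shoup's work \cite{Sho94}. The GCD circuit of \cite{AW24} filters the roots once for each possible multiplicity, which costs a factor of $n$. We filter only once, to obtain the squarefree part. We then form polynomials whose \emph{values} at a root are its multiplicities in the two inputs. Such polynomials come from the partial fraction expansion of $f'/f$, and have been used for squarefree factorization \cite{GS12}. One more modular composition takes the minimum of the two multiplicities at all roots simultaneously.

\subsection{Organization}

Section~\ref{sec:prelim} fixes the model and collects constant-depth polynomial arithmetic. Section~\ref{sec:grid}, the core of the paper, treats evaluation and interpolation near a grid. Section~\ref{sec:modcomp} applies this to multipoint evaluation and modular composition. Section~\ref{sec:roots} derives tools for working with the roots of a polynomial, and Section~\ref{sec:gcd} uses them to compute the GCD. Section~\ref{sec:open} lists open problems.

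\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Polynomials are given by their coefficients. Roots are taken in the algebraic closure of $\F$ and appear only in proofs. The bracket $[\mathcal P]$ is $1$ if the statement $\mathcal P$ holds and $0$ otherwise. Logarithms of numbers are in base $2$.

Let $h$ be monic of degree $\nu$ with roots $\alpha_1,\dots,\alpha_\nu$, listed with multiplicity. We write $p_j(h)=\sum_i\alpha_i^j$, so that $p_0(h)=\nu$, and $\rev(h)=x^\nu h(1/x)=\prod_i(1-\alpha_ix)$. We use Newton's identities in the forms
\begin{align}
\sum_{j\ge1}p_j(h)\,x^j&=-x\,\frac{\rev(h)'}{\rev(h)},\label{eq:newton1}\\
\rev(h)&\equiv\exp\Bigl(-\sum_{j=1}^n \frac{p_j(h)}{j}\,x^j\Bigr)\pmod{x^{n+1}}.\label{eq:newton2}
\end{align}
The first holds over every field. The second holds in characteristic zero or greater than $n$, where $\exp$ and $\log$ are mutually inverse isomorphisms between the additive group of series with constant term $0$ and the multiplicative group of series with constant term $1$, both taken modulo $x^{n+1}$.

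\subsection{Arithmetic Circuits}

A \emph{division-free} circuit is built from variables, constants in $\F$, and sum and product gates of unbounded fan-in. Our division-free constructions stay correct on inputs from any extension field of $\F$, so they compute their outputs as formal polynomials.

A \emph{piecewise} circuit \cite{AW24} may also use division gates and $\sel$ gates. A $\sel$ gate returns its first nonzero input, or zero if there is none. We use these two gates only in the combination $y/\sel(z,1)$, which never divides by zero. It equals $y/z$ when $z\ne0$, and for $y=z$ it gives the zero test $[z\ne0]$.

The following shorthand keeps the statements short.

\begin{definition}\label{def:cost}
A problem with parameter $n$ has \emph{cost $(\tau,\Delta)$} if for every $\eps>0$ there is a constant $C=C(\eps)$ with the following property. For every $n\ge C$, and every field with at least $n^\eps$ elements that satisfies any stated hypothesis on the characteristic, the problem has a circuit of size at most $n^{\tau+\eps}$ and depth at most $C\Delta(n)$.
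\end{definition}

We only use $\tau\ge1$ and $\Delta(n)\in\{1,\log\log n\}$. Composing a constant number of circuits of cost $(\tau,\Delta)$ or $(1,1)$, each with parameter $O(n)$, gives cost $(\tau,\Delta)$.

\subsection{Polynomial Arithmetic in Constant Depth}

The material here is standard, but we need size and depth bounds together, so we include proofs. It combines Toom--Cook multiplication with Newton iteration of high order (compare \cite{RT90}).

\begin{lemma}\label{lem:tensor}
Let $M$ be a fixed matrix with at most $\lambda$ rows and at most $\lambda$ columns. The map $v\mapsto M^{\otimes L}v$ has a division-free circuit of size $O(L\lambda^{L+1})$ and depth $2L$.
\end{lemma}

\begin{proof}
Apply $M$ along one tensor coordinate at a time. Each of the $L$ stages forms at most $\lambda^L$ linear combinations of at most $\lambda$ values.
\end{proof}

The next lemma reduces substitution of polynomials to substitution of field elements.

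\begin{lemma}\label{lem:subst}
Let $Q\in\F[z_1,\dots,z_\nu]$ have total degree at most $D\ge1$, and let $u_1,\dots,u_\nu\in\F[x]$ have degree less than $n$. Let $L\ge1$ and $\lambda=D\lceil n^{1/L}\rceil$, and suppose $|\F|\ge\lambda$. Then $Q(u_1,\dots,u_\nu)$ can be computed from $\lambda^L$ parallel evaluations of $Q$ at points of $\F^\nu$, using a division-free circuit with $O(\nu L\lambda^{L+1})$ further wires and $O(L)$ further depth.
\end{lemma}

\begin{proof}
Let $r=\lceil n^{1/L}\rceil$. Expanding exponents in base $r$, write $u_i=\tilde u_i(x,x^r,\dots,x^{r^{L-1}})$, where $\tilde u_i$ has degree less than $r$ in each of its $L$ variables. Then $Q(\tilde u_1,\dots,\tilde u_\nu)$ has degree less than $\lambda$ in each variable. Fix $\Lambda\subseteq\F$ of size $\lambda$. Evaluate every $\tilde u_i$ on $\Lambda^L$, apply $Q$ at each point, and interpolate. Evaluation and interpolation are tensor powers of a Vandermonde matrix and of an inverse Vandermonde matrix, so Lemma~\ref{lem:tensor} applies. Substituting $x,x^r,\dots$ back only requires adding coefficients.
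\end{proof}

\begin{lemma}\label{lem:basic}
Let $u,v\in\F[x]$ have degree at most $n$, and let $h$ be monic of a fixed degree at most $n$. The following have division-free circuits of cost $(1,1)$:
\begin{enumerate}
\item the product $uv$;
\item $1/u\bmod x^{n+1}$, when $u(0)=1$;
\item the quotient and remainder of $u$ by $h$;
\item $u^e\bmod h$, for any fixed $e\le n$;
\item $\exp(u)\bmod x^{n+1}$, when $u(0)=0$ and the characteristic is zero or greater than $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a large constant $L$ and let $D=\lfloor n^{1/L^2}\rfloor$, so that $D^{2L^2}>n$ for large $n$. Suppose $Q$ has two variables, degree $O(D)$, and a constant-depth circuit of size $O(D^2)$. Lemma~\ref{lem:subst} substitutes polynomials of degree at most $n$ into $Q$ in size $n^{1+O(1/L)}$ and depth $O(L)$, using $n^{O(1/L)}$ field elements. Each item needs $O(L^2)$ rounds, each consisting of one such substitution and $O(1)$ calls to earlier items.

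For (1), take $Q=z_1z_2$. For (2), start from $w=1$ and repeatedly replace $w$ by $w\sum_{i<D}(1-uw)^i\bmod x^{n+1}$. This raises $1-uw$ to the power $D$ modulo $x^{n+1}$, so $2L^2$ rounds suffice. For (3), let $\nu=\deg h$. The quotient $q$ satisfies
\[
x^{n-\nu}q(1/x)\equiv x^nu(1/x)/\rev(h)\pmod{x^{n-\nu+1}},
\]
and the remainder is $u-qh$. For (4), write $e$ in base $D$ and start from $w=1$. For each digit $c$, beginning with the most significant, replace $w$ by $w^Du^c\bmod h$. Here (3) is used with parameter $O(Dn)$.

For (5), start from $w=1$, and suppose $w\equiv\exp(u)\pmod{x^j}$. Compute $\psi=u-\log w\bmod x^{n+1}$, obtaining $\log w$ by integrating $w'/w$. Then $x^j$ divides $\psi$, so $w\sum_{i<D}\psi^i/i!$ agrees with $w\exp(\psi)=\exp(u)$ modulo $x^{\min(jD,n+1)}$. Again $2L^2$ rounds suffice.
\end{proof}

Finally, we need the theorem of Baur and Strassen \cite{BS83} in a form that preserves depth (compare \cite{KS91}).

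\begin{lemma}\label{lem:gradient}
Let $0<\eta\le1$. If a polynomial has a division-free circuit of size $\sigma$ and depth $\Delta$, then all of its first partial derivatives are computed by one division-free circuit of size $O(\sigma^{1+\eta})$ and depth $O(\Delta/\eta)$.
\end{lemma}

\begin{proof}
Replace each product gate by a tree of product gates of fan-in $O(\sigma^\eta)$ and depth $O(1/\eta)$. The size remains $O(\sigma)$. For a wire $e$ entering a gate $w$, let $c_e=1$ if $w$ is a sum, and let $c_e$ be the product of the other inputs of $w$ if $w$ is a product. Computing all $c_e$ takes $O(\sigma^{1+\eta})$ wires. Put $\bar v=1$ at the output gate and $\bar v=\sum_{e:v\to w}c_e\bar w$ at every other gate $v$. By the chain rule, the values $\bar v$ at the input variables are the partial derivatives. This backward pass has size $O(\sigma)$ and depth $O(\Delta/\eta)$.
\end{proof}

\section{Evaluation and Interpolation Near a Grid}\label{sec:grid}

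In this section we evaluate polynomials at points that are infinitesimally close to a grid. We first describe a table of auxiliary polynomials that makes evaluation and interpolation fast. We then show how to build the table. The interpolants we use have somewhat larger degree than necessary, and this slack spares us from ever reducing modulo the ideal of the points.

\subsection{Near-Grids and Tables}

Fix integers $S,b\ge1$ and $d,k\ge2$. Throughout this section $S$ is a constant, and the $O(\cdot)$ notation hides factors that depend only on $S$. Let
\[
R=\F[t]/(t^k),\qquad R_s=R[\bx_1,\dots,\bx_s]\quad(0\le s\le S),
\]
where each $\bx_i$ is a block of $b$ variables. The \emph{degree} of an element of $R_s$ is its largest degree in any single one of these variables. Define
\[
J=\lceil\log k\rceil,\qquad \delta_s=d(J+2)^s,\qquad D_s=\sum_{i=s}^S\delta_i,\qquad D=D_0,\qquad W=(2D+1)^b.
\]
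Note that $D\le2d(J+2)^S$ and $bD\le W$. We assume $|\F|\ge8kW$. Fix $\Gamma\subseteq\F$ of size $d$ and let $G=\Gamma^b$, so that $|G|\le W$.

\begin{lemma}\label{lem:mult}
Two elements of $R_s$ of degree at most $D$ can be multiplied by a division-free circuit of size $O(k^2W^{s+1})$ and depth $O(1)$.
\end{lemma}

\begin{proof}
Before truncation, the product has degree at most $2D$ in each of $sb$ variables and less than $2k$ in $t$. Kronecker substitution therefore reduces the problem to multiplying univariate polynomials of degree less than $N=2kW^s$. Apply Lemma~\ref{lem:subst} with $Q=z_1z_2$ and $L=S$. We have $\lambda\le4N^{1/S}\le8kW$, and the size is $O(N^{1+1/S})=O(k^2W^{s+1})$.
\end{proof}

In the size bounds below, additions are always dominated by multiplications.

\begin{definition}
A \emph{near-grid of level $s$} is a family $P=(P_q)_{q\in G^s}$ of points of $R^{sb}$ with $P_q\equiv q\pmod t$ for every $q$.
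\end{definition}

A near-grid of level $0$ is the single point of $R^0$. For $s\ge1$ we split off the last block, writing $q=(q',q'')$ with $q''\in G$, and $P_q=(P'_q,P''_q)$ with $P''_q\in R^b$. For $\beta\in G$, the \emph{slice}
\[
P^\beta=\bigl(P'_{(q',\beta)}\bigr)_{q'\in G^{s-1}}
\]
is a near-grid of level $s-1$. Similarly, a vector $v\in R^{G^s}$ has slices $v^\beta=(v_{(q',\beta)})_{q'}$.

\begin{definition}\label{def:table}
A \emph{table} for a near-grid of level $0$ is empty. A table for a near-grid $P$ of level $s\ge1$ consists of the following.
\begin{enumerate}
\item A table for each slice $P^\beta$.
\item For each $\beta\in G$ and $a\in\{0,\dots,D\}^b$, a polynomial $U_{\beta,a}\in R_{s-1}$ of degree at most $\delta_{s-1}$ such that $U_{\beta,a}(P'_q)=(P''_q)^a$ whenever $q''=\beta$.
\item For each $\beta\in G$, a polynomial $E_\beta\in R_s$ of degree at most $d+J\delta_{s-1}$ such that $E_\beta(P_q)=[q''=\beta]$ for all $q\in G^s$.
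\end{enumerate}
\end{definition}

Here $(P''_q)^a$ is the value of the monomial $\bx_s^a$ at $P''_q$. The polynomials $U_{\beta,a}$ eliminate the last block of variables on a slice, and the polynomials $E_\beta$ glue the slices back together.

\subsection{Using a Table}

We start with evaluation. It is important that it does not use part (3) of the table, since we will use evaluation to construct that part.

\begin{lemma}\label{lem:eval}
Let $P$ be a near-grid of level $s$, and let $f\in R_s$ have degree at most $D_s$. Given $f$ and parts (1) and (2) of a table for $P$, the vector $\Eval_P(f)=(f(P_q))_q$ can be computed by a division-free circuit of size $O(k^2W^{s+2})$ and depth $O(1)$.
\end{lemma}

\begin{proof}
For $s=0$, output $f$. For $s\ge1$, write $f=\sum_af_a\bx_s^a$ with $f_a\in R_{s-1}$, and compute
\[
f^\beta=\sum_af_aU_{\beta,a}\qquad(\beta\in G).
\]
If $q''=\beta$, then $f^\beta(P'_q)=\sum_af_a(P'_q)(P''_q)^a=f(P_q)$. The degree of $f^\beta$ is at most $D_s+\delta_{s-1}=D_{s-1}$. We may therefore finish by computing $\Eval_{P^\beta}(f^\beta)$ for all $\beta$ in parallel.

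Forming the $f^\beta$ takes at most $W^2$ multiplications in $R_{s-1}$. By Lemma~\ref{lem:mult}, the size $T_s$ satisfies $T_s\le WT_{s-1}+O(k^2W^{s+2})$. Each level adds constant depth, and there are at most $S$ levels.
\end{proof}

\begin{lemma}\label{lem:interp}
Given a table for a near-grid $P$ of level $s$ and a vector $v\in R^{G^s}$, a division-free circuit of size $O(k^2W^{s+2})$ and depth $O(1)$ computes a polynomial $\Interp_P(v)\in R_s$ of degree at most $\delta_s$ that takes the value $v_q$ at $P_q$ for every $q$. For a fixed table, the map $\Interp_P$ is $R$-linear.
\end{lemma}

\begin{proof}
For $s=0$, output the single entry of $v$. For $s\ge1$, output
\[
\Interp_P(v)=\sum_{\beta\in G}E_\beta\cdot\Interp_{P^\beta}(v^\beta).
\]
This is $R$-linear by induction. At $P_q$ only the term $\beta=q''$ survives, and its value is $v_q$. The degree is at most $d+(J+1)\delta_{s-1}\le\delta_s$, because $d\le\delta_{s-1}$. Besides the recursive calls we use at most $W$ multiplications in $R_s$, so the size obeys the same recurrence as in Lemma~\ref{lem:eval}.
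\end{proof}

\subsection{Building a Table}

Part (2) of a table only requires interpolation on the slices. Part (3) is itself an interpolation problem on $P$, so it appears to need the table we are building. However, modulo $t$ the $E_\beta$ can be taken to be Lagrange polynomials of the grid. Approximate $E_\beta$ give an approximate interpolation procedure, which we can apply to the errors of the $E_\beta$ themselves. Each such correction doubles the precision.

\begin{lemma}\label{lem:table}
Given a near-grid $P$ of level $s\le S$, a table for $P$ can be computed by a division-free circuit of size $O(Jk^2W^{s+3})$ and depth $O(J+\log(bD))$.
\end{lemma}

\begin{proof}
There is nothing to do for $s=0$. For $s\ge1$, first compute tables for all slices, recursively and in parallel.

\emph{Part (2).} Compute each $(P''_q)^a$ by a binary tree of at most $bD\le W$ multiplications in $R$. There are at most $W^{s+1}$ pairs $(q,a)$, so this takes size $O(k^2W^{s+3})$ and depth $O(\log(bD))$. Let $U_{\beta,a}$ be the result of applying $\Interp_{P^\beta}$ to the vector of values $(P''_q)^a$ with $q''=\beta$. By Lemma~\ref{lem:interp}, it has the required degree and values. These at most $W^2$ interpolations have total size $O(k^2W^{s+3})$.

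\emph{Part (3).} For $i=0,\dots,J$ we construct polynomials $E^{(i)}_\beta\in R_s$ of degree at most $d+i\delta_{s-1}$ whose errors
\[
e^{(i)}_\beta(q)=E^{(i)}_\beta(P_q)-[q''=\beta]
\]
are all divisible by $t^{2^i}$. Since $2^J\ge k$, we can then take $E_\beta=E_\beta^{(J)}$.

Let $E^{(0)}_\beta\in\F[\bx_s]$ be the Lagrange polynomial of degree less than $d$ that is $1$ at $\beta$ and $0$ on the rest of $G$. Its errors are divisible by $t$ because $P''_q\equiv q''\pmod t$.

Now let $i<J$. The degree of $E^{(i)}_\beta$ is at most $\delta_s\le D_s$. Parts (1) and (2) are available, so Lemma~\ref{lem:eval} computes the error vectors $e^{(i)}_\beta\in R^{G^s}$. Set
\[
I_{\beta,\gamma}=\Interp_{P^\gamma}\bigl((e^{(i)}_\beta)^\gamma\bigr),\qquad
E^{(i+1)}_\beta=E^{(i)}_\beta-\sum_{\gamma\in G}E^{(i)}_\gamma I_{\beta,\gamma}.
\]
The degree bound grows by $\delta_{s-1}$, as required. For any $q$ we have $I_{\beta,q''}(P'_q)=e^{(i)}_\beta(q)$, and hence
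\begin{align*}
e^{(i+1)}_\beta(q)&=e^{(i)}_\beta(q)-\sum_{\gamma\in G}\bigl([q''=\gamma]+e^{(i)}_\gamma(q)\bigr)I_{\beta,\gamma}(P'_q)\\
&=-\sum_{\gamma\in G}e^{(i)}_\gamma(q)\,I_{\beta,\gamma}(P'_q).
\end{align*}
The first factor of each term is divisible by $t^{2^i}$ by induction. So is the second, because $\Interp_{P^\gamma}$ is $R$-linear and its argument is divisible by $t^{2^i}$. Thus the new errors are divisible by $t^{2^{i+1}}$.

\emph{Size and depth.} One round uses at most $W$ evaluations at level $s$, at most $W^2$ interpolations at level $s-1$, and at most $W^2$ multiplications in $R_s$. It has size $O(k^2W^{s+3})$ and constant depth. The total size $T_s$ therefore satisfies $T_s\le WT_{s-1}+O(Jk^2W^{s+3})$, and each level adds depth $O(J+\log(bD))$. There are at most $S$ levels, which gives the stated bounds.
\end{proof}

\section{Multipoint Evaluation and Modular Composition}\label{sec:modcomp}

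We now pass from near-grids to arbitrary points, and then to modular composition.

\subsection{Multipoint Evaluation}

The points in the following theorem are unrestricted. In particular, they may coincide.

\begin{theorem}\label{thm:mme}
For every $\eps>0$ there is a constant $C$ such that the following holds whenever $C\le m\le d$ and $|\F|\ge d^{\eps m}$. Given $f\in\F[x_1,\dots,x_m]$ of degree less than $d$ in each variable, and $N$ points of $\F^m$, the values of $f$ at these points can be computed by a division-free circuit of size at most $(N+d^m)\,d^{\eps m}$ and depth at most $C\log d$.
\end{theorem}

\begin{proof}
Let $S$ be a large constant, and use Section~\ref{sec:grid} with $b=\lceil m/S\rceil$ and $k=md$. Add dummy variables so that $f$ has $Sb$ variables, and pad the points with zeros. Split the points into at most $N/d^m+1$ batches of at most $d^m\le|G^S|$ points. Repeating points if necessary, write a batch as $(a_q)_{q\in G^S}$, and define
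\[
P_q=q+t(a_q-q).
\]
This is a near-grid of level $S$. Build a table by Lemma~\ref{lem:table}, and compute all $f(P_q)\in R$ by Lemma~\ref{lem:eval}, which applies since $d\le D_S$. The polynomial $f(q+t(a_q-q))\in\F[t]$ has degree at most $m(d-1)<k$, so nothing is lost by reducing it modulo $t^k$. The sum of its coefficients is its value at $t=1$, which is $f(a_q)$.

It remains to estimate the parameters. Since $k\le d^2$, we have $J\le2\log d+1$. Take $C$ large in terms of $S$. Then
\[
2D+1\le4d(J+2)^S+1\le d^{1+1/S},\qquad b\le(1+1/S)\,m/S,
\]
so $W\le d^{(1+1/S)^2m/S}$. Also, any fixed constant times $Jk^2$ is at most $d^5\le d^{m/S}$. One batch therefore has size
\[
O(Jk^2W^{S+3})\le d^{(1+O(1/S))m},
\]
where the constant in the exponent is absolute. Its depth is $O(J+\log(bD))=O(\log d)$, and it needs $8kW\le d^{O(m/S)}$ field elements. Choosing $S$ to be a large multiple of $1/\eps$ completes the proof.
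\end{proof}

\subsection{Modular Composition}

In the modular composition problem with parameter $n$, we are given $u,g\in\F[x]$ of degree at most $n$ and a monic $h$ of a fixed degree between $1$ and $n$. The output is $u(g)\bmod h$. The next proof carries out the reduction of Kedlaya and Umans \cite{KU11} in constant depth.

\begin{theorem}\label{thm:modcomp}
Modular composition has division-free circuits of cost $(1,\log\log n)$.
\end{theorem}

\begin{proof}
Let $d=\lceil\log n\rceil$, and let $m$ be the least integer with $d^m>n$. Then $d^m\le dn$, the number $m$ tends to infinity with $n$, and $m\le d$ for large $n$. Write $u=\tilde u(x,x^d,\dots,x^{d^{m-1}})$, where $\tilde u$ has degree less than $d$ in each of its $m$ variables. Use Lemma~\ref{lem:basic}(4) to compute $g_i=g^{d^i}\bmod h$ for all $i<m$ in parallel. We have
\[
u(g)\equiv\tilde u(g_0,\dots,g_{m-1})\pmod h.
\]
Fix a large constant $L$, and apply Lemma~\ref{lem:subst} to $Q=\tilde u$, whose total degree is at most $d^2$. It computes $\tilde u(g_0,\dots,g_{m-1})$ from the values of $\tilde u$ at $N=O(nd^{2L})$ points, with $n^{1+1/L+o(1)}$ further wires and constant further depth. By Theorem~\ref{thm:mme} with $\eps=1/L$, these values can be computed in size $n^{1+1/L+o(1)}$ and depth $O(\log d)=O(\log\log n)$. The result has degree at most $d^2n$, and we reduce it modulo $h$ by Lemma~\ref{lem:basic}(3). Every step can be done with $n^{O(1/L)}$ field elements, and $L$ is arbitrary.
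\end{proof}

\begin{corollary}\label{cor:allfields}
Over every field, modular composition has division-free circuits of fan-in two, size $n^{1+o(1)}$, and depth $O(\log n\,(\log\log n)^3)$.
\end{corollary}

\begin{proof}
Suppose first that $|\F|\ge n$. In Theorem~\ref{thm:modcomp}, let $\eps$ tend to zero with $n$ slowly enough that $C(\eps)\le\log\log n$. This gives size $n^{1+o(1)}$ and depth $(\log\log n)^2$. Replacing each gate by a binary tree multiplies the size by $O(1)$ and the depth by $O(\log n)$.

If $|\F|<n$, build this circuit over an extension of degree $e=O(\log n)$ with at least $n$ elements. In a basis over $\F$ that contains $1$, each addition or multiplication in the extension takes $O(e^3)$ operations in $\F$ and depth $O(\log\log n)$.
\end{proof}

\subsection{Modular Composition in Constant Depth}

For Theorem~\ref{thm:mainconst} we use the algorithm of Brent and Kung \cite{BK78} in place of Theorem~\ref{thm:modcomp}. Here $\omega$ is the exponent of matrix multiplication over $\mathbb Q$.

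\begin{lemma}\label{lem:bk}
In characteristic zero or greater than $n$, modular composition has division-free circuits of cost $((\omega+1)/2,1)$.
\end{lemma}

\begin{proof}
Let $r=\lceil\sqrt{n+1}\,\rceil$ and write $u=\sum_{i,j<r}u_{ij}x^{i+rj}$. Compute $g^i\bmod h$ and $g^{rj}\bmod h$ for all $i,j<r$. The polynomials $v_j=\sum_iu_{ij}(g^i\bmod h)$ are the rows of the product of an $r\times r$ matrix and a matrix with $r$ rows and at most $r^2$ columns. This product splits into at most $r$ products of $r\times r$ matrices. The output is $\sum_jv_j\cdot(g^{rj}\bmod h)$, reduced modulo $h$. By Lemma~\ref{lem:basic}, everything except the matrix products has cost $(3/2,1)$.

Fix $\eta>0$ and a constant $L$. There is a bilinear algorithm over $\mathbb Q$ that multiplies $q_0\times q_0$ matrices, for some $q_0\ge2$, with at most $q_0^{\omega+\eta}$ products. For large $n$, its denominators are invertible in $\F$. Let $q=O(r^{1/L})$ be the least power of $q_0$ with $q^L\ge r$. A tensor power of the algorithm multiplies $q\times q$ matrices with $\rho$ products, where $q^2\le\rho\le q^{\omega+\eta}$. Take the $L$-th tensor power of this algorithm, and apply Lemma~\ref{lem:tensor} to its three linear maps. This multiplies $r\times r$ matrices in depth $O(L)$ and size $O(\rho^{L+1})=O(r^{(\omega+\eta)(1+1/L)})$. Since $\eta$ and $L$ are arbitrary, the $r$ matrix products have cost $((\omega+1)/2,1)$.
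\end{proof}

\section{Computing with the Roots of a Polynomial}\label{sec:roots}

This section turns modular composition into three operations on the roots of a polynomial $h$. We compute the polynomial whose roots are the values of $g$ at the roots of $h$, we invert the nonzero values among these, and we assign new multiplicities to the roots of $h$.

From here on, $(\tau,\Delta)$ stands for either of the pairs
\[
(1,\log\log n)\qquad\text{and}\qquad((\omega+1)/2,\,1),
\]
and every statement holds for both. Throughout this section, $\F$ has characteristic zero or greater than $n$.

\subsection{Polynomials of Unknown Degree}

The degrees of our intermediate results depend on the input. Unless we say that its degree is fixed, a monic polynomial $h$ of degree at most $n$ is now given by $n+1$ coefficients, and the circuit is not told its degree. We write $\tilde h=x^{n-\deg h}h$, which is monic of degree exactly $n$.

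\begin{lemma}\label{lem:degrees}
The following can be computed piecewise with cost $(1,1)$.
\begin{enumerate}
\item Given a nonzero $u$ of degree at most $n$: the field element $\deg u$, the monomial $x^{n-\deg u}$, the monic scalar multiple of $u$, and $u/x^\kappa$, where $x^\kappa$ is the largest power of $x$ dividing $u$.
\item Given a monic $h$ of degree at most $n$ and any $u$ of degree at most $2n$: the quotient and remainder of $u$ by $h$.
\item Given a monic $h$ of degree at most $n$: the power sums $p_0(h),\dots,p_{2n}(h)$. Conversely, given $p_0(h),\dots,p_n(h)$: the polynomial $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $u=\sum_iu_ix^i$. The sums $\sigma_j=\sum_{i\ge j}[u_i\ne0]$ for $1\le j\le n$ are coefficients of a single polynomial product. They are integers between $0$ and $n$, so by the hypothesis on the characteristic, $[\sigma_j\ne0]=[\deg u\ge j]$. Taking differences gives $c_j=[\deg u=j]$ for $0\le j\le n$. From these we get $\deg u=\sum_jjc_j$, the monomial $\sum_jc_jx^{n-j}$, and the leading coefficient $\sum_jc_ju_j$. The same procedure applied to $x^nu(1/x)$, whose degree is $n-\kappa$, gives $x^{n-\kappa}$. Then $u/x^\kappa$ is $x^{n-\kappa}u$ with its $n$ lowest coefficients dropped.

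(2) The quotient of $u$ by $h$ equals the quotient of $x^{n-\deg h}u$ by $\tilde h$. Apply Lemma~\ref{lem:basic}(3).

(3) We have $\rev(h)=\rev(\tilde h)$, so \eqref{eq:newton1} gives $p_j(h)$ for $j\ge1$, and part (1) gives $p_0(h)$. Conversely, \eqref{eq:newton2} and Lemma~\ref{lem:basic}(5) give $\rev(h)$, and reversing its $n+1$ coefficients gives $\tilde h$. Zero tests give $x^{\deg h}=\sum_{j\le n}[p_0(h)=j]\,x^j$. Finally, $h=x^{\deg h}\tilde h/x^n$.
\end{proof}

In particular, $u(g)\bmod h$ can be computed piecewise with cost $(\tau,\Delta)$ for $h$ of unknown degree: compose modulo $\tilde h$, and then reduce modulo $h$.

\subsection{The Characteristic Polynomial and the Resultant}

The power sums of the values $g(\alpha_i)$ are the partial derivatives of one linear combination of the outputs of a modular composition. This gives the following theorem, by the method of \cite{Sho94,BFSS06}.

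\begin{theorem}\label{thm:charpoly}
Let $h$ be monic of degree $\nu\le n$ with roots $\alpha_1,\dots,\alpha_\nu$, and let $g$ have degree at most $n$. The polynomial
\[
\chi(T)=\prod_{i=1}^\nu\bigl(T-g(\alpha_i)\bigr)
\]
and the resultant $\res(h,g)=(-1)^\nu\chi(0)$ can be computed piecewise with cost $(\tau,\Delta)$. If $\nu$ is fixed, the circuit can be taken to be division-free.
\end{theorem}

\begin{proof}
Consider the linear form $\ell(v)=\sum_iv(\alpha_i)$ on $\F[x]$. It vanishes on multiples of $\tilde h$, and $\ell(x^j)=p_j(h)$. For $u=\sum_{j\le n}u_jx^j$, we have
\[
\ell\bigl(u(g)\bmod\tilde h\bigr)=\sum_{j=0}^nu_j\,\ell(g^j)=\sum_{j=0}^nu_j\,p_j(\chi).
\]
Regard the coefficients of $u$, $g$, and $\tilde h$ and the values $\ell(1),\dots,\ell(x^{n-1})$ as inputs. By Theorem~\ref{thm:modcomp} or Lemma~\ref{lem:bk}, the left side has a division-free circuit of cost $(\tau,\Delta)$. Lemma~\ref{lem:gradient} gives its partial derivatives with respect to $u_0,\dots,u_n$ at the same cost. Set $u=0$ and supply the other inputs by Lemma~\ref{lem:degrees}. The outputs are $p_0(\chi),\dots,p_n(\chi)$, from which Lemma~\ref{lem:degrees}(3) recovers $\chi$. The sign is $(-1)^\nu=\sum_j(-1)^j[\nu=j]$.

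Zero tests and divisions were used only to locate the degree. If $\nu$ is fixed, they are not needed.
\end{proof}

\subsection{Reciprocals and Reweighting}

The next lemma inverts $g$ at every root of $h$ where this is possible. As a by-product, $1-gy$ is the indicator of the roots of $h$ at which $g$ vanishes.

\begin{lemma}\label{lem:recip}
Given a monic $h$ and a polynomial $g$, both of degree at most $n$, we can compute piecewise with cost $(\tau,\Delta)$ a polynomial $y$, reduced modulo $h$, such that $g(\alpha)y(\alpha)=1$ for every root $\alpha$ of $h$ with $g(\alpha)\ne0$. If $\gcd(g,h)=1$, then $gy\equiv1\pmod h$.
\end{lemma}

\begin{proof}
Compute $\chi$ by Theorem~\ref{thm:charpoly}, and use Lemma~\ref{lem:degrees}(1) to write $\chi=T^\kappa\chi_0$ with $\chi_0(0)\ne0$. Let
\[
\iota(T)=\frac{1-\chi_0(T)/\chi_0(0)}{T}\in\F[T],\qquad y=\iota(g)\bmod h.
\]
Then $1-gy\equiv\chi_0(g)/\chi_0(0)\pmod h$. Every nonzero value $g(\alpha)$ is a root of $\chi_0$, which proves the first claim. If $g$ and $h$ are coprime, then $\chi_0=\chi$. In that case $\chi_0(g)=\prod_i(g(x)-g(\alpha_i))$ is divisible by $\prod_i(x-\alpha_i)=h$.
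\end{proof}

Our last tool converts values at the roots into multiplicities.

\begin{lemma}\label{lem:reweight}
Let $h=\prod_\gamma(x-\gamma)^{m_\gamma}$, where $\gamma$ ranges over the distinct roots of $h$, and let $w\in\F[x]$. Suppose both have degree at most $n$. Suppose also that there are integers $\mu_\gamma\ge0$ with $\sum_\gamma\mu_\gamma\le n$ such that $m_\gamma w(\gamma)=\mu_\gamma$ as field elements. Then $\prod_\gamma(x-\gamma)^{\mu_\gamma}$ can be computed piecewise from $h$ and $w$ with cost $(1,1)$.
\end{lemma}

\begin{proof}
Write $w=\sum_iw_ix^i$. For $0\le j\le n$, the $j$-th power sum of the desired polynomial is
\[
\sum_\gamma\mu_\gamma\gamma^j=\sum_\gamma m_\gamma w(\gamma)\gamma^j=\sum_{i=0}^nw_i\,p_{i+j}(h).
\]
This is the coefficient of $x^{n+j}$ in the product of $x^nw(1/x)$ and $\sum_{l\le2n}p_l(h)x^l$. Now apply both directions of Lemma~\ref{lem:degrees}(3).
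\end{proof}

\section{The Greatest Common Divisor}\label{sec:gcd}

We now compute the GCD of two polynomials with a constant number of calls to the tools of Section~\ref{sec:roots}, and then treat many polynomials. Inputs are assumed to be monic, since Lemma~\ref{lem:degrees}(1) normalizes any nonzero polynomial.

\subsection{Multiplicities as Values}

We begin with the squarefree part. The idea of filtering the roots of one polynomial by the vanishing of another is from \cite{AW24}. Here a single filter, applied to the derivative, is enough.

\begin{lemma}\label{lem:squarefree}
Let $\F$ have characteristic zero or greater than $n$. Given $h=\prod_\gamma(x-\gamma)^{m_\gamma}$ of degree at most $n$, with distinct $\gamma$ and all $m_\gamma\ge1$, its squarefree part $\prod_\gamma(x-\gamma)$ can be computed piecewise with cost $(\tau,\Delta)$.
\end{lemma}

\begin{proof}
By the hypothesis on the characteristic, $h'+[\deg h=0]$ is nonzero. Let $h_1$ be its monic scalar multiple. Each $m_\gamma$ is nonzero in $\F$, so $\gamma$ has multiplicity exactly $m_\gamma-1$ in $h_1$.

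Use Lemma~\ref{lem:recip} to find $y$ with $h(\alpha)y(\alpha)=1$ at every root $\alpha$ of $h_1$ with $h(\alpha)\ne0$. The polynomial $w=(1-hy)\bmod h_1$ equals $1$ at the roots of $h_1$ that are roots of $h$, and $0$ at the other roots of $h_1$. Lemma~\ref{lem:reweight}, applied to $h_1$ and $w$, therefore gives $\prod_\gamma(x-\gamma)^{m_\gamma-1}$. The quotient of $h$ by this polynomial is the squarefree part.
\end{proof}

Once the roots have been made simple, multiplicities can be read off from a logarithmic derivative.

\begin{lemma}\label{lem:multiplicity}
Let $\F$ have characteristic zero or greater than $n$. Let $s=\prod_\gamma(x-\gamma)$ be squarefree, and let $f=\prod_\gamma(x-\gamma)^{a_\gamma}$ with all $a_\gamma\ge0$. Suppose both have degree at most $n$. From $s$ and $f$ we can compute piecewise with cost $(\tau,\Delta)$ a polynomial $A$, reduced modulo $s$, such that $A(\gamma)=a_\gamma$ for every root $\gamma$ of $s$.
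\end{lemma}

\begin{proof}
The quotient
\[
v=\frac{sf'}{f}=\sum_\gamma a_\gamma\frac{s}{x-\gamma}
\]
is a polynomial, and Lemma~\ref{lem:degrees}(2) computes it. It satisfies $v(\gamma)=a_\gamma s'(\gamma)$. Since $s$ has simple roots, $s'(\gamma)\ne0$. Lemma~\ref{lem:recip} gives $y$ with $s'(\gamma)y(\gamma)=1$ for all $\gamma$, and we take $A=vy\bmod s$.
\end{proof}

\subsection{Two Polynomials}

Multiplicities are integers between $0$ and $n$. Any function of the difference of two of them is therefore given by a polynomial of degree at most $2n$, which we can apply at all roots with one modular composition.

\begin{theorem}\label{thm:gcd}
Let $\F$ have characteristic zero or greater than $2n$. Given monic $f,g\in\F[x]$ of degree at most $n$, the polynomial $\gcd(f,g)$ and its degree can be computed piecewise with cost $(\tau,\Delta)$.
\end{theorem}

\begin{proof}
We use the preceding lemmas with parameter $2n$. Compute the squarefree part $s=\prod_\gamma(x-\gamma)$ of $fg$ by Lemma~\ref{lem:squarefree}, and write
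\[
f=\prod_\gamma(x-\gamma)^{a_\gamma},\qquad g=\prod_\gamma(x-\gamma)^{b_\gamma}.
\]
Lemma~\ref{lem:multiplicity} gives polynomials $A$ and $B$ with $A(\gamma)=a_\gamma$ and $B(\gamma)=b_\gamma$.

The integers $-n,\dots,n$ are distinct in $\F$. Hence there is a fixed polynomial $\varphi$ of degree at most $2n$ with $\varphi(j)=\max(j,0)$ for each of them. Compute
\[
w=\bigl(A-\varphi(A-B)\bigr)\bmod s
\]
by modular composition. At each root of $s$,
\[
w(\gamma)=a_\gamma-\max(a_\gamma-b_\gamma,0)=\min(a_\gamma,b_\gamma).
\]
Lemma~\ref{lem:reweight}, applied to $s$ and $w$, outputs $\prod_\gamma(x-\gamma)^{\min(a_\gamma,b_\gamma)}=\gcd(f,g)$. Lemma~\ref{lem:degrees}(1) gives its degree.
\end{proof}

\begin{corollary}\label{cor:bezout}
Under the same hypotheses and with the same cost, we can compute piecewise $\lcm(f,g)$ and the B\'ezout coefficients, that is, the polynomials $a,b$ with $af+bg=\gcd(f,g)$ and $\deg a<\deg(g/\gcd(f,g))$.
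\end{corollary}

\begin{proof}
Compute $\hat f=f/\gcd(f,g)$ and $\hat g=g/\gcd(f,g)$. The LCM is $\hat fg$. Since $\hat f$ and $\hat g$ are coprime, Lemma~\ref{lem:recip} gives $a$, reduced modulo $\hat g$, with $a\hat f\equiv1\pmod{\hat g}$. Take $b=(1-a\hat f)/\hat g$.
\end{proof}

The two choices of $(\tau,\Delta)$ give Theorems~\ref{thm:main} and~\ref{thm:mainconst}. We also record the version with bounded fan-in.

\begin{corollary}\label{cor:fanin}
In characteristic zero or greater than $2n$, the GCD of two polynomials of degree at most $n$, together with its degree, can be computed piecewise by circuits of fan-in two, size $n^{1+o(1)}$, and depth $O(\log n\,(\log\log n)^2)$.
\end{corollary}

\begin{proof}
Use Theorem~\ref{thm:gcd} with cost $(1,\log\log n)$, and let $\eps$ tend to zero slowly enough that $C(\eps)\le\log\log n$. Replace sum and product gates by binary trees. Our division and $\sel$ gates already have fan-in two.
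\end{proof}

\subsection{Many Polynomials}

A binary tree of GCD computations would multiply the depth by $\log m$ for $m$ inputs. We avoid this by comparing many multiplicities at once.

\begin{theorem}\label{thm:many}
Let $\F$ have characteristic zero or greater than $2n$, and let $\eps>0$. The GCD of $m$ monic polynomials of degree at most $n$ can be computed piecewise in size $O(mn^{\tau+\eps})$ and depth $O\bigl((1+\log m/\log n)\,\Delta(n)\bigr)$, for all $n$ that are large enough in terms of $\eps$.
\end{theorem}

\begin{proof}
Fix a large constant $L$ and let $K=\lfloor n^{1/L^2}\rfloor$. A tree of fan-in $K$ with $m$ leaves has at most $m$ internal nodes and depth $O(1+\log m/\log n)$. It therefore suffices to compute $\gcd(f_1,\dots,f_K)$ in size $n^{\tau+O(1/L)}$ and depth $O(\Delta(n))$.

Let $s$ be the squarefree part of $f_1$. For each $i$, apply Lemma~\ref{lem:multiplicity} to $f_i$ and the squarefree part of $f_1f_i$, and reduce the result modulo $s$. This gives $A_i$ such that $A_i(\gamma)$ is the multiplicity of $\gamma$ in $f_i$, for each root $\gamma$ of $s$.

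Let $\theta_>$ and $\theta_\ge$ be the polynomials of degree at most $2n$ that take the values $[c>0]$ and $[c\ge0]$ at the integers $c\in\{-n,\dots,n\}$. With fewer than $K^2$ parallel modular compositions, compute
\[
B_{ij}=\begin{cases}\theta_>(A_j-A_i)\bmod s&\text{if }j<i,\\ \theta_\ge(A_j-A_i)\bmod s&\text{if }j>i.\end{cases}
\]
The product $\prod_{j\ne i}B_{ij}(\gamma)$ is $1$ if $i$ is the first index at which the multiplicity of $\gamma$ is smallest, and $0$ otherwise. Hence the value of
\[
w=\sum_{i=1}^KA_i\prod_{j\ne i}B_{ij}
\]
at $\gamma$ is the multiplicity of $\gamma$ in the GCD.

This expression has degree $K$ in $K^2$ polynomials of degree less than $n$, and it has a constant-depth circuit of size $O(K^2)$. Lemma~\ref{lem:subst} computes $w$ in size $n^{1+O(1/L)}$ and constant depth. Reduce $w$ modulo $\tilde s$ by Lemma~\ref{lem:basic}(3), which preserves its values at the roots of $s$. Every root of the GCD is a root of $s$, so Lemma~\ref{lem:reweight} completes the computation.
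\end{proof}

\section{Conclusions and Open Problems}\label{sec:open}

We have seen that the GCD reduces in constant depth to a constant number of modular compositions and their transposes. We have also seen that modular composition is nearly linear once the evaluation points are viewed as a deformed grid. Three questions remain.

Can the depth in Theorem~\ref{thm:main} be made constant? The only part of our circuit with growing depth is the construction of the table in Lemma~\ref{lem:table}. A constant-depth version of Theorem~\ref{thm:mme}, by any method, would give the GCD in constant depth and size $O(n^{1+\eps})$. Even an exponent below $3/2$ in constant depth would be interesting.

Can the hypothesis on the characteristic be removed? Our circuits for modular composition do not need it. It enters when we recover a polynomial from its power sums and when we treat multiplicities as field elements. The circuits of \cite{BKR25,AKR25} avoid both steps, but we do not know how to make them exact and nearly linear at the same time.

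Finally, can the factor $n^{o(1)}$ be made polylogarithmic, so that exact computation matches the border results of \cite{AKR25}? We do not know this for modular composition even if the depth is unrestricted.

\end{document}
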